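# Large solitary waves and stationary bores for the free boundary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stevenson and Tice constructed solitary waves on a three-dimensional viscous layer for small forcing and small wave speed. We treat dimensions two and three, every speed, and forcing of any size. The small solutions belong to a continuum that either reaches every forcing amplitude or along which the free surface degenerates. When gravity and surface tension are strong enough, any prescribed forcing produces a solution. For small data we reach the optimal Lorentz decay class. In two dimensions, stationary waves are typically bores, and the limit of zero speed is discontinuous.

## 1. Problem and results

Let $n=d+1\in\{2,3\}$ and $b>0$. The speed, gravity, viscosity and surface tension are $\pi=(\gamma,g,\mu,\kappa)\in\mathcal P=\mathbb R\times(0,\infty)^3$. Put
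$$h=b+\eta,\qquad \Omega_\eta=\{(x,y):x\in\mathbb R^d,\ 0<y<h(x)\},\qquad N=(-\nabla\eta,1),\qquad \nu=N/|N|,$$
$$\mathbb Dv=\nabla v+\nabla v^{t},\qquad H=\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=\mathsf a(\nabla\eta):\nabla^2\eta .$$
The matrix $\mathsf a$ is positive definite. Primes on vectors denote horizontal components. Given a force and a stress $\mathbf f=(\mathcal F,\mathcal T)$, we study the system of [ST1]:
$$
\begin{cases}
(v-\gamma e_1)\cdot\nabla v-\mu\Delta v+\nabla(q+g\eta)=\mathcal F,\quad \nabla\cdot v=0&\text{in }\Omega_\eta,\\
(\mu\mathbb Dv-q-\kappa H)N=\mathcal TN,\quad (v-\gamma e_1)\cdot N=0&\text{on }y=h,\\
v=0&\text{on }y=0.
\end{cases}\tag{1}
$$

### Previous results

- Leoni and Tice [LT] constructed solitary waves for small data and $\gamma\ne0$.
- Stevenson and Tice [ST1] proved well-posedness for $n=3$, small $|\gamma|$, and small data with horizontal $L^r$ decay, $1<r<2$. Their method does not apply when $n=2$. They also survey the earlier stationary literature.
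- Banihashemi and Nguyen [BN] constructed large *periodic* waves of small speed near hydrostatic states. They list the existence of large solitary waves as open, with or without surface tension.
- For flow down an incline, Abraham and Wheeler [AW] found a global curve of roll waves, and traveling bores were constructed in [ST3].
- Global continuation in the forcing amplitude is known for periodic Darcy flow [N, NS] and for stationary viscous shallow water flow, including the solitary case [ST2].

### Function spaces

Fix $0<\alpha<\alpha'<1$, and let $Q_j=j+[-1,1]^d$ for $j\in\mathbb Z^d$.

If $d=1$, let $E=\ell^1(\mathbb Z)$. If $d=2$, let $E$ be the Lorentz space $\ell^{2,1}(\mathbb Z^2)$, or any $\ell^r(\mathbb Z^2)$ with $1<r<2$. In each case $\ell^1\subset E\subset\ell^{d,1}\subset\ell^2$, finitely supported sequences are dense, and Fatou's lemma holds. We write $E(C^{m,\alpha})$ for the functions whose $C^{m,\alpha}$ norms over $\{x\in Q_j\}$ form a sequence in $E$.

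The data norm is $\|\mathbf f\|=\|([\mathbf f]_j)\|_E$, where
$$[\mathbf f]_j=\|\mathcal F\|_{C^{1,\alpha'}(Q_j\times[0,\infty))}+\|\mathcal T\|_{C^{2,\alpha'}(Q_j\times[0,\infty))}.$$

On $\Omega=\mathbb R^d\times[0,1]$ set $(u,p)(x,z)=(v,q)(x,h(x)z)$. As in [ST1], we use the Piola transform
$$w=(hu',\ u_n-z\nabla h\cdot u').$$
Then $\nabla\cdot w=0$ if and only if $\nabla\cdot v=0$, and $w_n=v\cdot N$ on the top. For $U=(w,p,\eta)$ put
$$[U]_j=\|w\|_{C^{2,\alpha}(Q_j\times[0,1])}+\|p\|_{C^{1,\alpha}(Q_j\times[0,1])}+\|\nabla\eta\|_{C^{2,\alpha}(Q_j)},\qquad \|U\|_X=\|([U]_j)\|_E .$$

Let $K=\mathbf 1_{x>0}$ if $d=1$, and $K=x/(2\pi|x|^2)\in L^{2,\infty}$ if $d=2$. Convolution with $K$ maps $L^{d,1}$ to $L^\infty$, and to $C_0$ when $d=2$. If $\nabla\eta\in L^{d,1}$, then $\eta-K*\nabla\eta$ is constant. We normalize this constant to zero. This means $\eta(-\infty)=0$ if $d=1$, and $\eta\to0$ at infinity if $d=2$.

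Let $X$ be the Banach space of normalized $U$ with $\|U\|_X<\infty$, $\nabla\cdot w=0$ and $w|_{z=0}=0$. Thus $\|\eta\|_\infty\le C\|U\|_X$. Define
$$X_\gamma=\{U\in X:w_n|_{z=1}+\gamma\partial_1\eta=0\},\qquad \mathcal O_\gamma=\{U\in X_\gamma:\inf h>0\}.$$
In $X_\gamma$ the flux $J=\int_0^1w'\,dz$ satisfies
$$\nabla\cdot J=\gamma\partial_1\eta.\tag{2}$$
For $d=1$ this gives $J=\gamma\eta$. Hence solutions in $\mathcal O_\gamma$ are classical **solitary** waves, except that $\eta(+\infty)$ may be nonzero when $(d,\gamma)=(1,0)$.

Finally, fix any $\beta\in(0,1)$ and measure the degeneracy of the surface by
$$\mathfrak D(\eta)=\frac1{\inf h}+\begin{cases}\|\eta\|_{C^1(\mathbb R)},&n=2,\\ \|\eta\|_{C^{1,\beta}(\mathbb R^2)},&n=3.\end{cases}$$

### New results

**Theorem 1 (global continuation).** Let $\pi\in\mathcal P$ and $\|\mathbf f\|<\infty$. Let $\mathcal S$ be the set of $(\lambda,U)\in[0,\infty)\times\mathcal O_\gamma$ solving (1) with data $\lambda\mathbf f$, and let $\mathcal C$ be its connected component containing $(0,0)$. Then $\mathcal S\cap\{\lambda+\mathfrak D\le M\}$ is compact for every $M$, and
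$$\sup_{\mathcal C}\,(\lambda+\mathfrak D)=\infty .$$
Thus $\mathcal C$ contains a solution for every $\lambda\ge0$ unless $\mathfrak D$ is unbounded on it.

The velocity, the pressure, the curvature and the behavior at infinity do not enter this alternative.

**Corollary 2 (large waves under a moving pressure).** Let $\mathcal F=0$ and $\mathcal T=-\Phi(x)I$ with $0\ne\Phi\in C_c^\infty$.

1. For every $\gamma$, the quantity $\mathfrak D(\eta)+\|v\|_{H^1}$ is unbounded on $\mathcal C$.
2. For every $M$ and all sufficiently small $|\gamma|$, the set $\mathcal C$ contains waves with $\mathfrak D>M$.
3. If $\gamma=0$ and $\Phi\ge0$, there is no solution for large $\lambda$. So the second alternative in Theorem 1 cannot be removed.

**Theorem 3 (arbitrary data).** Let $(\gamma,g_0,\mu,\kappa_0)\in\mathcal P$ and $\|\mathbf f\|<\infty$ be arbitrary. For all sufficiently large $t$, problem (1) with $(g,\kappa)=(tg_0,t\kappa_0)$ has a solution in $\mathcal O_\gamma$.

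In particular, there is no restriction on the Reynolds number.

**Theorem 4 (small data).** For each compact $\mathcal P_0\subset\mathcal P$ there are $\varepsilon,\delta,C>0$ with the following property. If $\pi\in\mathcal P_0$ and $\|\mathbf f\|\le\varepsilon$, then (1) has exactly one solution $U\in\mathcal O_\gamma$ with $\|U\|_X\le\delta$, and $\|U\|_X\le C\|\mathbf f\|$. Moreover:

(a) If $n=3$, the map $(\pi,\mathbf f)\mapsto U\in X$ is continuous. If $n=2$, its restrictions to $\{\gamma\ne0\}$ and $\{\gamma=0\}$ are continuous.

(b) If $n=2$, the stationary solution satisfies
$$\eta(+\infty)=\frac3{gb^3}\int_{\mathbb R}\Big(\int_0^b\big(by-\tfrac{y^2}2\big)\mathcal F_1\,dy+\tfrac{b^2}2\mathcal T_{12}(x,b)\Big)dx+O(\|\mathbf f\|^2).$$
The solitary waves converge locally uniformly to it as $\gamma\downarrow0$. As $\gamma\uparrow0$ they converge locally uniformly to a stationary solution whose elevation vanishes at $+\infty$. The two limits therefore differ whenever the displayed jump is nonzero.

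(c) The class $\ell^{d,1}$ is optimal among Lorentz spaces. There is a smooth $\mathbf f$, with $([\mathbf f]_j)\in\ell^{d,s}$ for all $s>1$, such that no nonzero multiple of $\mathbf f$ admits a stationary solution with $([U]_j)\in\ell^2$ and $h,1/h$ bounded.

By local Sobolev embedding, the data and solutions of [ST1] lie in our spaces with $E=\ell^r$ and $\alpha'$ small. For small data their solutions therefore coincide with ours. We retain their hypothesis $g,\kappa>0$, and we do not claim uniqueness of large solutions.

## 2. A local elliptic estimate

Under flattening, $\nabla$ becomes
$$\nabla_h=\mathsf A\nabla=(\nabla_x-zh^{-1}\nabla h\,\partial_z,\ h^{-1}\partial_z).$$
Let $\mathbb D_h$ be the corresponding symmetrized gradient, and let $\Delta_h^0=\mathsf A_{ij}\mathsf A_{ik}\partial_j\partial_k$. We use the scaled norms
$$|f|_{m,r}=\sum_{i\le m}r^i\|\nabla^if\|_\infty+r^{m+\alpha}[\nabla^mf]_\alpha .$$

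**Lemma 5.** Let $0<r\le1/8$, $Z_0\in\Omega$, and $D_r=\Omega\cap B_r(Z_0)$. Assume $M^{-1}\le h\le M$ and $|\nabla h|_{2,r}\le M$. Let $W$ be an $\mathbb R^d$-valued function with $|W|_{2,r}\le M$. If $d=1$, $W$ may instead be an arbitrary constant.

Suppose $(u,p,\zeta)\in C^{2,\alpha}\times C^{1,\alpha}\times C^{3,\alpha}$, $u$ is constant on $z=0$, and in $D_{2r}$
$$-\mu\Delta_h^0u+\nabla_hp=f_1,\qquad\nabla_h\cdot u=f_2,$$
$$(\mu\mathbb D_hu-p-\kappa\,\mathsf a(\nabla h):\nabla^2\zeta)N=f_3,\qquad u\cdot N-W\cdot\nabla\zeta=f_4\quad\text{on }z=1.$$
Then
$$|u|_{2,r}+r|p|_{1,r}+|\nabla\zeta|_{2,r}\le C\big(r^2|f_1|_{0,r}+r|(f_2,f_3)|_{1,r}+|f_4|_{2,r}+\|(u,rp,\nabla\zeta)\|_\infty\big).$$
The left norms are over $D_r$ and the right norms over $D_{2r}$. Boundary functions are measured on the top parts of these sets. The constant depends only on $M,\alpha,\mu,\kappa$, locally uniformly in $\mu,\kappa$.

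The same estimate, without $\zeta$, holds for the slip conditions $(\mu\mathbb D_hu\,N)_{\tan}=f_3$, $u\cdot N=f_4$.

*Proof.* Rescale to $r=1$ and cover by interior balls and half-balls. At the top, subtract a constant from $\zeta$, cut it off, extend it harmonically, and regard it as another unknown. The Stokes system together with Laplace's equation is Douglis–Nirenberg elliptic, with weights $2,1,3$ for $u,p,\zeta$.

The assertion is now the local Schauder estimate of [ADN, §9]. Its constant is uniform if the coefficients are bounded in the relevant Hölder norms and their frozen values range over a compact set on which the complementing condition holds. For the Dirichlet problem that condition is classical.

Write the last top condition as $\tau u\cdot N-W'\cdot\nabla\zeta=\tau f_4$, where $W'=\tau W$. Take $\tau=1$ if $W$ is bounded by $M$, and $\tau=(1+W^2)^{-1/2}$ in the other case. To obtain a compact set we must also allow $d=1$, $\tau=0$, $W'=\pm1$.

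Freeze the coefficients and undo the linear change of variables. Consider a homogeneous half-space solution that has frequency $\xi\neq0$ and decays away from the boundary. Green's formula gives
$$\frac\mu2\int|\mathbb Dv|^2dy=-\kappa(\mathsf a\xi\cdot\xi)\,\hat\zeta\ \overline{\hat v\cdot N},\qquad \tau\,\hat v\cdot N=i(W'\cdot\xi)\hat\zeta .$$
If $\tau\ne0$, the right side of the first identity is purely imaginary. If $\tau=0$, then $\hat\zeta=0$. In either case $\mathbb Dv=0$. Decay gives $v=0$ and $q=0$, and the stress condition gives $\hat\zeta=0$. This is the complementing condition. For the slip conditions the boundary term vanishes at once. ∎

## 3. The flat linear problem

Let $Y=E(C^{0,\alpha}(\Omega))\times E(C^{1,\alpha}(\mathbb R^d))$, with local norms also denoted $[\cdot]_j$. The left sides of the momentum and stress equations define $\mathcal G(U)\in Y$. Problem (1) becomes
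$$\mathcal G(U)=\mathcal B(U)\mathbf f:=(\mathcal F(x,hz),\ \mathcal T(x,h)N),\qquad U\in\mathcal O_\gamma .$$

Each component of $\mathcal G(U)$ has the form $G(z,h,\mathsf j)$. Here $\mathsf j$ lists the derivatives of $w,p,\nabla\eta$ up to orders $2,1,2$, or $1,0,1$ on the boundary. The function $G$ is smooth for $h>0$, and $G(z,h,0)=0$. The linearization at the rest state of depth $c>0$ is
$$L_cU=\partial_{\mathsf j}G(z,c,0)\,\mathsf j .$$
In physical variables on $0<y<c$, the equation $L_cU=(f,k)$ reads
$$-\gamma\partial_1v-\mu\Delta v+\nabla(q+g\eta)=f,\qquad(\mu\mathbb Dv-q-\kappa\Delta\eta)e_n=k .$$

**Proposition 6.** The map $L_c:X_\gamma\to Y$ is an isomorphism. Its inverse $S_\pi:Y\to X$ is bounded locally uniformly in $\pi$. It is strongly continuous on $\mathcal P$ if $d=2$, and on each of $\{\gamma\ne0\}$ and $\{\gamma=0\}$ if $d=1$.

*Proof.* **Step 1: the symbol.** Take the horizontal Fourier transform of
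$$-\gamma\partial_1v-\mu\Delta v+\nabla\tilde q=f,\quad\nabla\cdot v=0,\quad(\mu\mathbb Dv-\tilde q)e_n|_{y=c}=k,\quad v|_{y=0}=0.$$
This is a first-order ODE system for $(v',\partial_yv',v_n,\tilde q)\in\mathbb C^{2n}$ with $2n$ boundary conditions. By Green's formula the homogeneous problem has only the zero solution, for every $\xi\in\mathbb R^d$ including $0$. The solution operator
$$T(\xi):C^{0,\alpha}[0,c]\times\mathbb C^n\to C^{2,\alpha}[0,c]\times C^{1,\alpha}[0,c]$$
is therefore smooth in $(\xi,\pi)$.

For $e\in\mathbb C^d$, let $\mathsf M(\xi)e=\int_0^cv'\,dy$ be the flux produced by $f=(e,0)$ and $k=0$. Then
$$\operatorname{Re}(\bar e\cdot\mathsf Me)=\frac\mu2\int_0^c|\mathbb Dv|^2dy.$$
This is positive for $e\neq0$, because $v=0$ forces $\tilde q=0$ and then $e=0$. Hence, on bounded sets of frequencies,
$$\rho(\xi)=(g+\kappa|\xi|^2)\,\xi\cdot\mathsf M(\xi)\xi\quad\text{satisfies}\quad\operatorname{Re}\rho\asymp|\rho|\asymp|\xi|^2 .$$

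Now suppose $U\in X_\gamma$ and $L_cU=(f,k)$. Put $\tilde q=q+\kappa\Delta\eta$, and let $\hat J^0$ be the flux of $T(\hat f,\hat k)$. By (2), the system is equivalent to
$$(\hat v,\hat{\tilde q})=T\big(\hat f-(g+\kappa|\xi|^2)(\widehat{\nabla\eta},0),\ \hat k\big),\qquad \widehat{\nabla\eta}=\sigma\hat J^0,\qquad\sigma=\frac{\xi\otimes\xi}{\rho-i\gamma\xi_1}.\tag{3}$$
In particular $L_c$ is injective.

**Step 2: bounded frequencies.** Let $\varphi\in C_c^\infty(\mathbb R^d)$. The multiplier $\varphi T$ has a Schwartz kernel depending continuously on $\pi$. We show that $(\varphi\sigma)(D)$ is bounded on $E(C^0)$, with the uniformity and continuity stated in the proposition. On $\operatorname{supp}\varphi$,
$$|\rho-i\gamma\xi_1|\gtrsim|\xi|^2+|\gamma\xi_1|.$$

Let $d=2$. The last bound gives $|\xi^\iota\partial^\iota(\varphi\sigma)|\le C$ for $\iota\in\{0,1\}^2$. By the Marcinkiewicz multiplier theorem [Gr], used similarly in [ST1], the operator is uniformly bounded on every $L^s$, $1<s<\infty$. By interpolation it is bounded on $L^{2,1}$.

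Plancherel's theorem and dominated convergence give strong continuity in $\pi$ on $L^2$. Interpolation and density extend this to $L^s$ and $L^{2,1}$. Finally, $E(C^0)$ embeds in the corresponding space $L^r$ or $L^{2,1}$, and convolution with a Schwartz function maps that space back to $E(C^0)$. This proves the claim for $d=2$.

Let $d=1$. Write $\rho=\xi^2m(\xi)$, where $m$ is smooth and $m_0=m(0)=gc^3/(3\mu)$. Then
$$\sigma=\frac1{m_0}\Big(1-\frac\gamma{\gamma+im_0\xi}\Big)+\frac{\xi^2(m_0-m)}{(\xi m-i\gamma)(\xi m_0-i\gamma)} .$$
The first term is the Fourier transform of a measure of mass at most $2/m_0$. The second, multiplied by $\varphi$, is uniformly Lipschitz. It is thus bounded in $H^1$ and has a uniformly integrable kernel. On each of $\{\gamma\ne0\}$ and $\{\gamma=0\}$, the symbol $\sigma=\xi/(\xi m-i\gamma)$ is smooth in $(\xi,\pi)$, which gives continuity.

**Step 3: all frequencies.** Let $\|U\|_0=\|(w,p,\nabla\eta)\|_{E(C^0)}$. Let $\Pi=\varphi(\epsilon D_x)$, with $\varphi$ real and even and $\varphi(0)=1$. Then $\|U-\Pi U\|_0\le C\epsilon\|U\|_X$.

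Apply Lemma 5 with $h=c$ and $W=-\gamma e_1$, take $E$ norms, and absorb intermediate norms by interpolation. For a fixed small $\epsilon$ and all $U\in X$ we obtain
$$\|U\|_X\le C\big(\|L_cU\|_Y+\|w_n|_{z=1}+\gamma\partial_1\eta\|_{E(C^{2,\alpha})}+\|\Pi U\|_0\big).\tag{4}$$
By (3) and Step 2, this gives $\|U\|_X\le C\|L_cU\|_Y$ on $X_\gamma$.

For data with bounded horizontal spectrum, (3) defines a solution in $X_\gamma$. For general $F\in Y$, solve with data $\varphi(D_x/l)F$ and let $l\to\infty$, using Arzelà–Ascoli and Fatou's lemma.

Finally, apply (4) at parameter $\pi$ to $S_\pi F-S_{\pi_0}F$. The first two terms are $O(|\pi-\pi_0|)$. The third tends to zero by Step 2. ∎

## 4. The nonlinear operator

Let $U,\tilde U$ satisfy
$$\sup_j([U]_j+[\tilde U]_j)\le M,\qquad M^{-1}\le h,\tilde h\le M.\tag{5}$$
Write $V=U-\tilde U=(\dot w,\dot p,\dot\eta)$. Let $\langle V\rangle_j$ be its $C^2\times C^1\times C^3$ norm over $Q_j$. A star denotes summation over the indices $i$ with $|i-j|_\infty\le1$. Put
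$$\delta_j(c)=[U]_j+[\tilde U]_j+\|(h-c,\tilde h-c)\|_{C^0(Q_j)}.$$

Since $\partial_hG(z,h,0)=0$, the fundamental theorem of calculus gives
$$[\mathcal G(U)-\mathcal G(\tilde U)-L_cV]_j\le C\delta_j(c)[V]_j+C([U]_j+[\tilde U]_j)\|\dot\eta\|_{C^0(Q_j)}.\tag{6}$$
Similarly,
$$[\mathcal B(U)\mathbf f]_j\le C[\mathbf f]_j,\qquad[(\mathcal B(U)-\mathcal B(\tilde U))\mathbf f]_j\le C[\mathbf f]_j\|\dot\eta\|_{C^3(Q_j)}.\tag{7}$$
The map $\mathcal G$ is smooth on $X\cap\{\inf h>0\}$. The map $U\mapsto\mathcal B(U)\mathbf f$ is $C^1$: continuity of its derivative follows by interpolation, because $\alpha'>\alpha$.

Suppose both states satisfy the divergence, bottom and kinematic conditions. Then $\dot u=u-\tilde u$ satisfies
$$\dot u\cdot N-(\tilde u'-\gamma e_1)\cdot\nabla\dot\eta=0\quad\text{on }z=1.$$
Subtract the other equations as well. Then $(\dot u,\dot p,\dot\eta)$ solves the system of Lemma 5 with right side $\mathcal G(U)-\mathcal G(\tilde U)$, up to errors bounded by $C(\|\dot u\|_{C^{1,\alpha}}+\|\dot\eta\|_{C^{2,\alpha}})$. Hence
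$$[V]_j\le C\big([\mathcal G(U)-\mathcal G(\tilde U)]_j+\langle V\rangle_j\big)^*.\tag{8}$$
This estimate is local and does not use the normalization of $\eta$.

**Lemma 7.** Fix $\pi$, $M$ and $c>0$. Let $c_j=c$ if $(d,\gamma)=(1,0)$ and $j>0$, and let $c_j=b$ otherwise. There is $\delta>0$ with the following property. If $U,\tilde U\in\mathcal O_\gamma$ satisfy (5), and $\delta_j(c_j)\le\delta$ for $|j|>R\ge2$, then
$$\|V\|_X\le C_R\Big(\|\mathcal G(U)-\mathcal G(\tilde U)\|_Y+\big\|([U]_j+[\tilde U]_j)\|\dot\eta\|_{C^0(Q_j)}\big\|_E+\sum_{|j|\le R+2}\langle V\rangle_j\Big).$$

*Proof.* We first show that
$$\|V\|_X\le C\|([L_{c_j}V]_j)\|_E+C\sum_{|j|\le2}[V]_j .$$
Unless $(d,\gamma)=(1,0)$, this is Proposition 6.

In that remaining case the flux vanishes. So $\dot w=(\partial_z\psi,-\partial_x\psi)$, where $\psi=\int_0^z\dot w_1$ vanishes on both boundaries. Let $\theta(x)$ be smooth, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. Multiplying $(\psi,\dot p,\partial_x\dot\eta)$ by $\theta$ defines $V^+\in X_0$. Apply Proposition 6 to $V^+$ at depth $c$, and to $V-V^+$ at depth $b$.

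To finish, use (6) for $|j|>R$ and absorb $C\delta\|V\|_X$. For $|j|\le R$, use $[L_{c_j}V]_j\le C[V]_j$ and (8). ∎

**Lemma 8.** The derivative in $U$ of $\mathcal G(U)-\lambda\mathcal B(U)\mathbf f$ is Fredholm of index zero at every point of $\mathbb R\times\mathcal O_\gamma$.

*Proof.* Apply Lemma 7 to $U$ and $U+tV$, taking $c=h(+\infty)$ when $(d,\gamma)=(1,0)$. Divide by $t$ and let $t\to0$. This bounds $\|V\|_X$ by $C\|D\mathcal G(U)V\|_Y$ plus a seminorm of $V$.

That seminorm is compact, by Arzelà–Ascoli and because the tails of $([U]_j)$ tend to zero in $E$. So $D\mathcal G(U)$ has closed range and finite-dimensional kernel. Its index is constant on the convex set $\mathcal O_\gamma$, and it is zero at $U=0$. By (7), the derivative of $\mathcal B(U)\mathbf f$ is compact. ∎

## 5. Identities

A solution of (1) has *finite energy* if $([U]_j)\in\ell^2$ and $h,1/h$ are bounded. No normalization of $\eta$ is required. In this section $U$ is such a solution.

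**Energy.** For solenoidal test fields $\phi$ vanishing on the bottom,
$$\int_{\Omega_\eta}\Big((v-\gamma e_1)\cdot\nabla v\cdot\phi+\frac\mu2\mathbb Dv:\mathbb D\phi\Big)=\int_{\Omega_\eta}(\mathcal F-g\nabla\eta)\cdot\phi+\int_{\mathbb R^d}(\mathcal TN+\kappa HN)\cdot\phi\big|_{y=h}\,dx.\tag{9}$$
Take $\phi=v$. The convective term vanishes by the kinematic condition. The capillary term is
$$-\kappa\gamma\int H\partial_1\eta=\kappa\gamma\int\partial_1\big(\sqrt{1+|\nabla\eta|^2}-1\big)=0.$$
The gravity term is $-g\int\nabla\eta\cdot J$. It vanishes because (2) makes $\widehat{\nabla\eta}\cdot\overline{\hat J}$ purely imaginary. Thus
$$\frac\mu2\int_{\Omega_\eta}|\mathbb Dv|^2=\int_{\Omega_\eta}\mathcal F\cdot v+\int_{\mathbb R^d}\mathcal TN\cdot v\big|_{y=h}\,dx.\tag{10}$$

On each column $\Omega_\eta\cap\{x\in Q_j\}$, Korn's inequality and the no-slip condition give $\|v\|_{H^1}\le C\|\mathbb Dv\|_{L^2}$. The constant depends only on bounds for $h$, $1/h$ and $\nabla h$; apply [ADM] after extending $v$ by zero below the bottom. Consequently
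$$\|v\|_{H^1}+\|v\|_{L^6}\le C\|\mathbf f\|,\tag{11}$$
where $C$ depends on those bounds and on $\mu$, but not on $\gamma,g,\kappa$.

**The surface equation.** Let $P=q+g\eta$ and
$$\Xi=(P-\mu\,\nu\cdot\mathbb Dv\,\nu+\nu\cdot\mathcal T\nu)|_{y=h}.$$
The normal stress condition says $g\eta-\kappa H=\Xi$. Differentiating,
$$g\,\partial_i\eta-\kappa\nabla\cdot(\mathsf a(\nabla\eta)\nabla\partial_i\eta)=\partial_i\Xi.\tag{12}$$

**The flux.** We derive an exact form of Reynolds' lubrication equation. Up to errors $O([U]_j^2)$ over $Q_j$, the horizontal momentum and stress equations are
$$-\gamma h^{-1}\partial_1w'-\mu h^{-1}\Delta_xw'-\mu h^{-3}\partial_z^2w'+\nabla_xp+g\nabla\eta=\mathcal F',$$
$$\mu(h^{-2}\partial_zw'+\nabla_xw_n)=(\mathcal TN)'\quad\text{on }z=1.$$
Let $\omega=z-z^2/2$. Then $\int_0^1\omega=1/3$ and $-\int_0^1\omega\,\partial_z^2w'=J-\frac12\partial_zw'|_{z=1}$. Multiply the first equation by $h^3\omega$ and integrate in $z$. Moving powers of $h$ inside horizontal derivatives creates further quadratic errors. We obtain
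$$\mu J+\frac g{12}\nabla h^4=\mathsf R+\sum_i\partial_i\mathsf B_i,\tag{13}$$
where
$$\mathsf R=h^3\int_0^1\omega\,\mathcal F'(x,hz)\,dz+\frac{h^2}2(\mathcal TN)'+O([U]_j^2),$$
$$\mathsf B_i=\int_0^1\omega\,(\mu h^2\partial_iw'+\gamma h^2\delta_{i1}w'-h^3pe_i)\,dz-\frac\mu2h^2w_n|_{z=1}\,e_i .$$
The error is a smooth expression in $(z,h,\mathsf j)$, integrated in $z$ or evaluated at $z=1$. Its bound is uniform under (5). It does not involve $g$, and it involves $\kappa$ only through $\kappa H\nabla\eta$. In particular $\mathsf R\in L^{d,1}$ and $\mathsf B_i\in L^2\cap C_0$.

**Recovering the height.** Suppose in addition that $U\in\mathcal O_\gamma$. If $\gamma=0$, then
$$\frac g{12}(h^4-b^4)=K*\mathsf R+\sum_i\Delta^{-1}\partial_i\nabla\cdot\mathsf B_i.\tag{14}$$
For $d=1$ we have $J=0$, and (14) is the integral of (13). For $d=2$, project (13) onto gradients, which removes $J$. The two sides of (14) then have the same gradient. Both lie in $C_0+L^2$, so they agree.

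If $\gamma\ne0$, (2) gives $(\gamma\partial_1-\Delta)\eta=\nabla\cdot(J-\nabla\eta)$. In the same way,
$$\eta=\mathsf t(D)\cdot(J-\nabla\eta),\qquad\mathsf t(\xi)=\frac{i\xi}{|\xi|^2+i\gamma\xi_1}.\tag{15}$$
Here $\mathsf t(D)$ maps $L^2$ to $C_0+L^2$, because $\mathsf t$ is bounded for $|\xi|\ge1$ and square integrable for $|\xi|\le1$. For $d=1$ it is bounded everywhere. For $d=2$,
$$\int_{|\xi|\le1}|\mathsf t|^2=2\pi\int_0^1\frac{ds}{\sqrt{s^2+\gamma^2}}<\infty .$$
This integrability is the mechanism used in [LT].

## 6. The surface controls all local norms

**Proposition 9.** If $(\lambda,U)\in\mathcal S$ and $\lambda+\mathfrak D(\eta)\le M$, then $\sup_j[U]_j\le C(M,\pi,\mathbf f)$.

*Proof.* We use blow-up arguments in the spirit of Simon [Si], passing to subsequences freely and suppressing the sequence index. By the $L^6$ bound (11), for $0<\varrho\le1$,
$$\|v\|_\infty\le C\varrho^{-1/2}+\sup_{|Z-Z'|\le\varrho}|v(Z)-v(Z')|.\tag{16}$$

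**Step 1: if $n=3$, then $v$ is bounded in $C^\beta$.** We may assume $\beta\le1/2$.

On $\{y\le1/(2M)\}$ the bound follows from (11) and the local $W^{2,s}$ Stokes estimates [Ga, Ch. IV]. Indeed, $v\cdot\nabla v\in L^{3/2}$ gives $v\in W^{2,3/2}_{\rm loc}$. Then $v\cdot\nabla v\in L^2_{\rm loc}$, which gives $v\in W^{2,2}_{\rm loc}\subset C^{1/2}_{\rm loc}$.

Suppose $\Lambda=[v]_\beta\to\infty$ along a sequence. Choose $Z_0,Z_1$ at distance $r$ with $|v(Z_0)-v(Z_1)|\ge\Lambda r^\beta/2$. With $\varrho=\Lambda^{-1/(\beta+1/2)}$, (16) gives
$$\|v\|_\infty\le C\varrho^{-1/2}=C\Lambda\varrho^\beta.$$
Hence $r\le C\varrho\to0$ and $r\|v\|_\infty\to0$. The points stay away from the bottom.

The functions
$$\frac{v(Z_0+rZ)-v(Z_0)}{\Lambda r^\beta}$$
have Hölder seminorm one. After Hölder extension they converge locally uniformly to a field $\tilde v$. On the limit domain $D$, this field is solenoidal, nonconstant, and $O(|Z|^\beta)$. Since $\nabla\eta$ is bounded in $C^\beta$, $D$ is either $\mathbb R^3$ or a half-space. In the latter case the boundaries converge locally in $C^1$.

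Test (9) with $\phi((Z-Z_0)/r)$, where $\phi\in C_c^\infty(\mathbb R^3)$ is solenoidal, and divide by $\Lambda r^{1+\beta}$.

- The force, stress and gravity terms tend to zero.
- The convective term is $O(r\|v-\gamma e_1\|_\infty)\to0$, after an integration by parts using the kinematic condition.
- For the capillary term use $HN=\sum_i\partial_i\mathsf s_i(\nabla\eta)$, where
$$\mathsf s_i(\chi)=(1+|\chi|^2)^{-1/2}\big((1+|\chi|^2)e_i-\chi_i\chi,\ \chi_i\big).$$
Subtract the constant $\mathsf s_i(\nabla\eta(x_0))$ and integrate by parts. The term is $O(1/\Lambda)$.

Moving the derivative in the viscous term onto $\phi$, we conclude that
$$-\int_D\tilde v\cdot\Delta\phi+\int_{\partial D}\tilde v\cdot\mathbb D\phi\,\nu=0.\tag{17}$$
In particular $\operatorname{curl}\tilde v$ is harmonic and $\tilde v$ is biharmonic. If $D=\mathbb R^3$, sublinear growth makes $\tilde v$ constant, a contradiction.

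Otherwise rotate so that $D=\{y<0\}$. Let $f$ have horizontal Fourier transform in $C_c^\infty((\mathbb R^2\setminus0)\times(-\infty,0))$. Solve
$$-\Delta\phi+\nabla\varpi=f,\qquad\nabla\cdot\phi=0,\qquad(\mathbb D\phi-\varpi)e_3|_{y=0}=0.$$
For each $\xi\ne0$ this ODE has a three-dimensional space of decaying modes and three boundary conditions. Green's formula gives uniqueness, and hence existence. The resulting $(\phi,\varpi)$ decreases rapidly with all derivatives.

We have $\phi=\operatorname{curl}\int_{-\infty}^y(\phi_2,-\phi_1,0)$. Extending and cutting off this potential shows that $\phi$ is admissible in (17). It follows that $\int_D\tilde v\cdot f=0$.

Thus each $\tilde v(\cdot,y)$ has spectrum in $\{0\}$, and by sublinear growth it is constant in $x$. A biharmonic function of $y$ alone with sublinear growth is constant. This contradiction bounds $[v]_\beta$, and (16) then bounds $\|v\|_\infty$.

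**Step 2: choice of scale.** Now let $n\in\{2,3\}$. With norms over the whole strip, set
$$\mathcal N(r)=r|\nabla u|_{1,r}+r^2|\nabla p|_{0,r}+r|\nabla^2\eta|_{1,r}.$$
It suffices to prove $\mathcal N(r_0)\le1$ for a uniform $r_0>0$. The no-slip and normal stress conditions then bound $u$ and $p$ themselves.

If this fails, there are solutions and scales $r\to0$ with $\mathcal N(r)=1$. By (16), $\|u\|_\infty\le Cr^{-1/2}$. We claim that
$$r\|\nabla u\|_\infty+r\|\nabla^2\eta\|_\infty\to0.\tag{18}$$
For $n=3$, Step 1 shows that $u$ and $\nabla\eta$ oscillate by $O(r^\beta)$ on balls of radius $r$. Interpolation with $\mathcal N(r)=1$ gives (18).

**Step 3: proof of (18) for $n=2$.** Suppose $r|\nabla v|$, or $r|\eta''|$ on the surface, stays bounded below at some points. If these points lie within $O(r)$ of a boundary, let $Z_0$ be their vertical projections onto it. Otherwise let $Z_0$ be the points themselves.

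Consider $v(Z_0+rZ)-v(Z_0)$ and $rq(Z_0+rZ)$. At the top, $rq(Z_0)$ is bounded by the normal stress condition. In the other cases subtract it. Since $\mathcal N(r)=1$, the rescaled velocity, pressure and surface converge locally in $C^2$, $C^1$ and $C^3$.

The rescaled convective term is $O(r^{1/2})$, so the limit $(\tilde v,\tilde q)$ solves the homogeneous Stokes system in a domain $D$. The Dirichlet integral is scale invariant in two dimensions, so $\nabla\tilde v\in L^2(D)$ by (11). There are four cases.

1. $D=\mathbb R^2$.
2. $D$ is a half-plane and $\tilde v=0$ on $\partial D$.
3. $Z_0$ is on the top and $v(Z_0)-\gamma e_1$ converges. Add its limit to $\tilde v$. Then $D$ is a Lipschitz subgraph, and on its boundary $\tilde v\cdot N=0$ and $(\mu\mathbb D\tilde v-\tilde q)N=\kappa HN$.
4. $Z_0$ is on the top and $|v(Z_0)|\to\infty$. Divide the kinematic condition by $|v(Z_0)|$. In the limit a fixed unit vector is tangent to $\partial D$. So $\partial D$ is a line and the traction vanishes.

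Write $\tilde v=\nabla^\perp\psi$ with $\psi(0)=0$. In cases 2 and 3, $\psi=0$ on $\partial D$. Flatten the boundary by a shear. In polar coordinates, $\nabla\tilde v\in L^2$ implies that the angular means of $\tilde v$ are $O(\sqrt{\log R})$. Poincaré's inequality then gives
$$R^{-1}\|\tilde v\|_{L^2(D\cap B_R)}+R^{-2}\|\psi\|_{L^2(D\cap B_R)}\le C\sqrt{\log R}\qquad(R\ge2).$$

Test the Stokes system with $\nabla^\perp(\theta_R\psi)$, where $\theta_R$ is a standard cutoff between $B_R$ and $B_{2R}$. The boundary term vanishes in all four cases, so
$$\int_{D\cap B_R}|\mathbb D\tilde v|^2\le C\sqrt{\log R}\ \|\nabla\tilde v\|_{L^2(D\cap(B_{2R}\setminus B_R))}.$$
For $R=2^l$ the last norms form a sequence in $\ell^2$. The right side therefore has lower limit zero.

Hence $\mathbb D\tilde v=0$. Since $\nabla\tilde v\in L^2$, the field $\tilde v$ is constant, and so is $\tilde q$. In case 3 the curvature is then constant. It is the derivative of a bounded function on $\mathbb R$, so it vanishes. This contradicts the choice of the points and proves (18).

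**Step 4: conclusion.** By (18) and interpolation,
$$r|\nabla u|_{0,r}+r^2\|\nabla^2u\|_\infty\to0.$$
The momentum equation gives $r^2\|\nabla p\|_\infty\to0$. The normal stress condition gives $rp\to0$ uniformly on the top.

Take any $Z_0\in\Omega$. Let $Z_1=(x_0,1)$ if $D_{2r}$ meets the top, and $Z_1=Z_0$ otherwise. Apply Lemma 5 to
$$u-u(Z_1),\qquad p-p(Z_1),\qquad\zeta=\eta-\nabla\eta(x_0)\cdot x,\qquad W=u'(Z_1)-\gamma e_1.$$
For $d=2$, $W$ is bounded by Step 1. For $d=1$, no bound is needed.

Subtracting the kinematic conditions at $x$ and $x_0$ gives $f_4=0$. Also $f_2=0$ and $f_3=\lambda\mathcal TN+p(Z_1)N$, so $r|f_3|_{1,r}\to0$. The term $f_1$ consists of force, gravity, convection, and products $\mathsf A\,\nabla\mathsf A\,\nabla u$. Therefore
$$r^2|f_1|_{0,r}\le C\big(r^{1/2}+r|\nabla u|_{0,r}\big)\to0.$$
The supremum norms on the right of Lemma 5 also tend to zero. All these limits are uniform in $Z_0$. Hence $\mathcal N(r)\to0$, a contradiction. ∎

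## 7. Compactness at infinity

**Lemma 10.** A finite-energy solution with $\sup_j[U]_j$, $h$ and $1/h$ bounded by $M$ satisfies
$$\|([U]_j)\|_{\ell^2}\le C\|\mathbf f\|.\tag{19}$$
Let $U_k$ be such solutions, with data $\lambda_k\mathbf f$ and speeds $\gamma_k$, where $(\lambda_k,\gamma_k)$ converges. Then a subsequence converges locally in $C^2\times C^1\times C^3$ and satisfies
$$\lim_{R\to\infty}\sup_k\sum_{|j|>R}[U_k]_j^2=0.$$
Along it, $\mathsf R_k$ converges in $L^{d,1}$, and $J_k$, $\nabla\eta_k$, $\mathsf B_{i,k}$ converge in $L^2\cap L^\infty$.

*Proof.* Let $l_j$ be the $L^2$ norm of $(u,p,\nabla\eta)$ over $Q_j$, and let $s_j=\|u\|_{C^2(Q_j\times[0,1])}+[\mathbf f]_j$. Use (8) with the rest state $\tilde U=(0,0,\eta(j))$, and interpolate. For every $\epsilon>0$,
$$[U]_j\le\big(\epsilon[U]_j+C_\epsilon l_j+C[\mathbf f]_j\big)^*,\qquad s_j\le\epsilon[U]_j+C_\epsilon\|u\|_{L^2(Q_j\times[0,1])}+[\mathbf f]_j.\tag{20}$$

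Over $Q_j$ the momentum equation gives $|\nabla P|\le Cs_j$, and hence $|\nabla\Xi|\le Cs_j$. Since $\partial_yq=\partial_yP$, the normal stress condition gives $|p|\le C(s_j+|\nabla^2\eta|)$. Testing (12) with $\theta^2\partial_i\eta$, where $0\le\theta\le1$, yields
$$\|\theta\nabla\eta\|_{L^2}+\|\theta\nabla^2\eta\|_{L^2}+\|\theta p\|_{L^2}\le C\big\|\big(s_j\sup_{Q_j}\theta\big)\big\|_{\ell^2}+C\|\nabla\theta\|_\infty\|\nabla\eta\|_{L^2}.\tag{21}$$
Take $\theta=1$. Then (20) and (21) give
$$\|([U]_j)\|_{\ell^2}\le C\|(s_j)\|_{\ell^2}\le C\epsilon\|([U]_j)\|_{\ell^2}+C_\epsilon(\|u\|_{L^2}+\|\mathbf f\|).$$
With (11), this proves (19).

For the sequence, Arzelà–Ascoli gives a local limit. By (19) the limit is a finite-energy solution, so it satisfies (10). The right sides of (10) converge, because the data have small $\ell^2$ tails. Hence the total dissipation converges to that of the limit.

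The dissipation over bounded sets also converges, so its tails are uniformly small. By Korn's inequality on columns, so are the $L^2$ tails of $u_k$.

The second inequality in (20), together with (19), now makes the tails of $(s_j)$ uniformly small. Apply (21) with $\theta=0$ on $B_R$, $\theta=1$ outside $B_{2R}$, and $|\nabla\theta|\le C/R$. This gives the same conclusion for $(l_j)$. The first inequality in (20) gives it for $([U_k]_j)$.

The last assertion follows from local convergence and these tail bounds, since $|\mathsf R_k|\le C([\mathbf f]_j+[U_k]_j^2)$ on $Q_j$ and $\ell^1\subset E$. ∎

**Proposition 11.** The set $\mathcal S\cap\{\lambda+\mathfrak D\le M\}$ is compact.

*Proof.* Take a sequence in this set. By Proposition 9, Lemma 10 applies. By (14) or (15), either $h_k^4$ or $\eta_k$ is Cauchy in $L^\infty+L^2$. A uniformly Lipschitz sequence that is Cauchy in $L^\infty+L^2$ is uniformly Cauchy, as one sees by averaging over small balls. So $\eta_k$ converges uniformly, and by interpolation in the global $C^3$ norm.

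If $(d,\gamma)=(1,0)$, let $c=\lim_kh_k(+\infty)$. In every case the hypothesis of Lemma 7 holds for $U_k,U_l$, with one fixed $R$ and all large $k,l$. By (7), the sequence $\mathcal G(U_k)=\lambda_k\mathcal B(U_k)\mathbf f$ is Cauchy in $Y$. Lemma 7 therefore gives
$$\|U_k-U_l\|_X\le o(1)\,(1+\|U_k\|_X+\|U_l\|_X)\qquad(k,l\to\infty).$$
Fixing a large $l$ shows that the sequence is bounded in $X$. The same inequality then shows that it is Cauchy. Its limit belongs to the set. ∎

## 8. Proofs of the main results

### Proof of Theorem 1

By Proposition 11, it remains to show that $\mathcal C$ is not compact. We use the standard mod 2 degree argument. As in [NS], uniqueness for zero forcing excludes a closed loop.

Let $F(\lambda,U)=\mathcal G(U)-\lambda\mathcal B(U)\mathbf f$. By (19), the only zero of $F(0,\cdot)$ is $U=0$. It is nondegenerate by Proposition 6. By Lemma 8, $F$ is a $C^1$ Fredholm map, so $\mathcal S$ is locally compact.

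Suppose $\mathcal C$ is compact. A compact component of a locally compact metric space lies in a compact open subset. Let $\mathcal K\subset\mathcal S$ be such a subset. Choose an open neighborhood $\mathcal U$ of $\mathcal K$ with $\mathcal U\cap\mathcal S=\mathcal K$. After shrinking $\mathcal U$, there is a nonzero finite-dimensional space $Y_0\subset Y$ with
$$\operatorname{Ran}D_UF+Y_0=Y\quad\text{on }\mathcal U.$$

Then $\mathcal M=\mathcal U\cap\{\lambda\ge0\}\cap F^{-1}(Y_0)$ is a $C^1$ manifold of dimension $\dim Y_0+1$, with boundary at $\lambda=0$. The map $F:\mathcal M\to Y_0$ has compact zero set $\mathcal K$. It has exactly one zero on the boundary, and that zero is nondegenerate.

Give a relatively compact neighborhood of $\mathcal K$ in $\mathcal M$ a compatible smooth structure, and approximate $F$ there in $C^1$ by a smooth map [H]. The preimage of a small regular value is a compact one-dimensional manifold with exactly one boundary point. This is impossible. ∎

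### Proof of Corollary 2

Suppose $\mathfrak D\le M$. Choose $\theta\in C_c^\infty(\mathbb R^d)$ with $\int\Phi\,\partial_1\theta=1$. Choose a smooth $\chi(y)$ that vanishes near $0$ and equals $1$ for $y\ge1/(2M)$. Test (9) with
$$\phi=(\theta\,\partial_y\chi\,e_1,\ -\chi\,\partial_1\theta),$$
using the divergence form of $H$. This gives
$$\lambda\le C(1+\|v\|_{H^1}^2),$$
where $C$ depends on $M$ and is locally uniform in $\gamma$. With Theorem 1, this proves the first assertion.

The right side of (10) equals $\lambda\gamma\int\Phi\,\partial_1\eta$, so $\|v\|_{H^1}^2\le C|\gamma|\lambda$. For small $|\gamma|$, the amplitude $\lambda$ is therefore bounded on $\mathcal S\cap\{\mathfrak D\le M\}$. Theorem 1 gives the second assertion.

If $\gamma=0$, then $v=0$. So $P$ is constant, and the normalization gives $P=0$. Hence $g\eta-\kappa H=-\lambda\Phi$. Integrating over a ball $B\supset\operatorname{supp}\Phi$ gives
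$$\lambda\int\Phi\le gb|B|+\kappa|\partial B|,$$
which proves the third assertion. ∎

### Proof of Theorem 3

Put $\|\eta\|_*=\|\eta\|_\infty+\|\nabla\eta\|_{\ell^2(C^{2,\alpha})}$, which is continuous on $X$. We claim that, for large $t$, every solution with $0\le\lambda\le1$ and $\|\eta\|_*\le b/2$ satisfies $\|\eta\|_*\le b/4$.

The claim suffices. If $\mathcal C$ did not meet $\{\lambda=1\}$, connectedness would give $\lambda<1$ and $\|\eta\|_*\le b/4$ on $\mathcal C$, contradicting Theorem 1.

All constants below are independent of $t\ge1$. The pair $(v,P)$ solves the Navier–Stokes equations with
$$v\cdot N=-\gamma\partial_1\eta,\qquad(\mu\mathbb Dv\,N-\lambda\mathcal TN)_{\tan}=0.$$
Neither $g$ nor $\kappa$ appears in this problem. Let $a_j=\|u\|_{C^{2,\alpha}}+\|\nabla P\|_{C^{0,\alpha}}$, with norms over $Q_j$. Apply the slip version of Lemma 5 to $u$ and $P$ minus a constant, bounding the oscillation of $P$ by the momentum equation. With all norms over $Q_j$,
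$$a_j\le C\big([\mathbf f]_j+\|\nabla\eta\|_{C^{2,\alpha}}+\|u\|_{C^2}+\|u\otimes\nabla u\|_{C^{0,\alpha}}\big)^*.\tag{22}$$

Let $A=\sup_ja_j$. Interpolation with the $L^6$ bound (11) gives
$$\|u\|_{C^s}\le C(1+A)^{(s+1/2)/(5/2+\alpha)}\qquad(0\le s\le2).$$
Thus (22) yields $A\le C(1+A)^\vartheta$ with
$$\vartheta=\frac{\max(5/2,\ 2+\alpha)}{5/2+\alpha}<1.$$
So $A\le C$. The last term in (22) is then at most $C\|u\|_{C^2}$ over $Q_j$. Summing, interpolating and using (11), we get $\|(a_j)\|_{\ell^2}\le C$.

It follows that $\nabla\Xi$ is bounded in $\ell^2(C^{0,\alpha})$. Divide (12) by $t$. The energy estimate and the interior Schauder estimate give
$$\|\nabla\eta\|_{\ell^2(C^{2,\alpha})}\le C/t.\tag{23}$$
Hence $g\nabla\eta$ and $\kappa H$ are bounded in $\ell^2(C^{1,\alpha})$. By the normal stress condition and $\nabla q=\nabla P-g\nabla\eta$, the sequence $([U]_j)$ is bounded in $\ell^2$. Therefore $\mathsf R$ is bounded in $L^{d,1}$, and $J$ and $\mathsf B_i$ are bounded in $L^2$.

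For every $\epsilon>0$ and all large $t$ we can now write $\eta=\eta^1+\eta^2$, with $\|\eta^1\|_\infty\le\epsilon$ and $\|\eta^2\|_{L^2}\le C_\epsilon$. If $\gamma=0$, this follows from (14), since $g\to\infty$ and $|\eta|\le b^{-3}|h^4-b^4|$. If $\gamma\ne0$, split (15) at a sufficiently small frequency.

Averaging over balls of radius $\sqrt t$ and using (23),
$$\|\eta\|_\infty\le\epsilon+C_\epsilon t^{-d/4}+Ct^{-1/2}.$$
Together with (23), this proves the claim. ∎

### Proof of Theorem 4

**Existence, uniqueness and (a).** Solutions in a small ball of $X$ are exactly the fixed points of
$$U\mapsto S_\pi\big(\mathcal B(U)\mathbf f-\mathcal G(U)+L_bU\big).$$
By (6), (7) and Proposition 6, this map has Lipschitz constant $C(\delta+\|\mathbf f\|)$ on $\{\|U\|_X\le\delta\}$. Its value at $0$ has norm at most $C\|\mathbf f\|$. It is therefore a uniform contraction of that ball for suitable $\delta$ and $\varepsilon$. The strong continuity of $S_\pi$ gives (a).

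**(b)** Let $x\to+\infty$ in (14). This gives
$$\frac g{12}\big(h(+\infty)^4-b^4\big)=\int_{\mathbb R}\mathsf R.$$
Since $\|U\|_X\le C\|\mathbf f\|$, the stated expansion follows.

Now let $\gamma_k\downarrow0$. By Lemma 10, a subsequence of the solutions converges locally to a stationary solution $U_*$ with $\|([U_*]_j)\|_E\le\delta$. Put $\Theta_k=\frac g{12}(h_k^4-b^4)-\mathsf B_k$. Since $J_k=\gamma_k\eta_k$, identity (13) becomes
$$\partial_x\Theta_k+\Gamma_k(\Theta_k+\mathsf B_k)=\mathsf R_k,\qquad\Gamma_k=\frac{12\mu\gamma_k}{g(h_k+b)(h_k^2+b^2)}>0,\qquad\Theta_k(-\infty)=0.$$
Variation of constants gives
$$|\Theta_k(x)|\le\int_{-\infty}^x|\mathsf R_k|+\sup_{(-\infty,x]}|\mathsf B_k|.$$
By Lemma 10, the right side tends to zero as $x\to-\infty$, uniformly in $k$. Hence $\eta_*(-\infty)=0$, and uniqueness identifies $U_*$ with the stationary solution in $\mathcal O_0$. The reflection $x\mapsto-x$ gives the assertion for $\gamma\uparrow0$.

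**(c)** Take $\mathcal T=0$ and $\mathcal F=(\nabla\Phi,0)$, where $\Phi=\log\log(e+|x|^2)$. Then
$$[\mathbf f]_j\le\frac C{(1+|j|)\log(2+|j|)},$$
and this sequence lies in $\ell^{d,s}$ for every $s>1$.

Consider a stationary finite-energy solution with data $\lambda\mathbf f$. The right side of (10) is $\lambda\int\nabla\Phi\cdot J$. It vanishes because $\nabla\Phi,J\in L^2$ and $\nabla\cdot J=0$. Thus $v=0$, and $q+g\eta-\lambda\Phi$ is constant. Since $q$ and $\eta$ are bounded and $\Phi$ is not, $\lambda=0$. ∎
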